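\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}_\theta}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Complex convexity and non-embeddability]{Complex convexity and non-existence of bi-Lipschitz embeddings for Heisenberg groups and slit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the five-dimensional discrete Heisenberg group has no bi-Lipschitz embedding into any complex uniformly convex Banach space. This class contains $L^1$, the trace class and, after renorming, every Banach lattice of finite cotype. For duals of $C^*$-algebras, including all non-commutative $L^1$ spaces, we obtain the same conclusion for the three-dimensional group. We also show that the three-dimensional version of Merenkov's slit carpet, which has a regular map onto a cube, embeds into none of these spaces.
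\end{abstract}

\maketitle

\section{Introduction}

Question 8 of Heinonen and Semmes \cite{HS} asks whether an Ahlfors regular space that can be folded into a Euclidean space, by a regular map, can also be bi-Lipschitz embedded in one. David and Eriksson-Bique \cite{DEB} showed that it cannot: the slit carpet of Merenkov \cite{Me} embeds in no uniformly convex Banach space. They asked what happens in $L^1$, and there the answer changes. Eriksson-Bique and Joutsenlahti \cite{EBJ} proved that the carpet embeds in $L^1$, although it embeds in no space with the Radon--Nikod\'ym property.

The same division runs through the study of the most important doubling space, the Heisenberg group. Differentiation and convexity rule out targets with the Radon--Nikod\'ym property \cite{CK06,LN}, and give sharp distortion bounds in uniformly convex targets \cite{ANT,LaN}. These methods fail in $L^1$. That the group does not embed in $L^1$ either is a theorem of Cheeger and Kleiner \cite{CK10a,CK10b}, made quantitative in \cite{CKN}, made sharp by Naor and Young \cite{NY18,NY22}, and extended to other nilpotent groups in \cite{EGLNN}. All of this work on $L^1$ starts by writing an $L^1$ metric as a superposition of cuts. No such representation is available in the trace class $S_1$, or in a lattice such as $L^1(\ell^4)$. This leaves the following.

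\begin{question}\label{q:main}
\textit{Is there a convexity property, shared by $L^1$ and the uniformly convex spaces, that excludes the Heisenberg group? Does the discrete Heisenberg group embed in $S_1$? Does every Ahlfors regular space with a regular map into a Euclidean space embed in $L^1$?}
\end{question}

We answer the first part positively and the other two negatively. The property is a classical one. A complex Banach space is \textit{complex uniformly convex} if, quantitatively, its unit sphere contains no complex discs. Line segments in the sphere are allowed. The spaces $L^1$ and $S_1$, and the duals of all $C^*$-algebras, have this property with power type $2$. Section \ref{sec:notation} contains the definitions.

Write $\Gamma^3$ and $\Gamma^5$ for the discrete Heisenberg groups of dimensions three and five, and $\Gamma^3_n$ and $\Gamma^5_n$ for their balls of radius $n$. Our main result is the following.

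\begin{theorem}\label{thm:H5}
There is no bi-Lipschitz map $f\colon\Gamma^5\to B$, for any complex uniformly convex Banach space $B$. If $B$ has power type $q$, then every embedding of $\Gamma^5_n$ in $B$ has distortion at least $c(\log n)^{1/(3q)}$, where $c>0$ depends only on $B$.
\end{theorem}

In particular, $\Gamma^5_n$ requires distortion $c(\log n)^{1/6}$ in $S_1$. The theorem also settles the problem for Banach lattices: \textit{a Banach lattice contains a bi-Lipschitz copy of $\Gamma^5$ if and only if it does not have finite cotype.} Indeed, lattices of finite cotype can be renormed to be complex uniformly convex, while a Banach space without finite cotype contains every locally finite metric space \cite{BL}.

The three-dimensional group is smaller, and so harder to exclude. We can exclude it from all non-commutative $L^1$ spaces.

\begin{theorem}\label{thm:H3}
The balls $\Gamma^3_n$ do not embed with uniformly bounded distortion in duals of $C^*$-algebras. In particular, there is no bi-Lipschitz map from $\Gamma^3$ into $S_1$, or into the predual of any von Neumann algebra.
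\end{theorem}

The commutative case of Theorem \ref{thm:H3} is the Cheeger--Kleiner theorem, of which we thus obtain a short proof that uses neither cuts nor sets of finite perimeter.

Finally we return to slits. In each dyadic subcube of $[0,1]^3$, cut along a central horizontal square of half the side length, and let $\M^3$ be the resulting space with its path metric. This is Merenkov's construction one dimension higher; spaces of this kind were studied by Hakobyan \cite{Hak}. The space $\M^3$ is Ahlfors $3$-regular, and closing the slits is a regular map onto the cube.

\begin{theorem}\label{thm:slit}
There is no bi-Lipschitz map $f\colon\M^3\to B$, for any complex uniformly convex Banach space $B$.
\end{theorem}

So the answer to the question of Heinonen and Semmes remains negative when $L^1$ is allowed as the target.

The idea behind Theorems \ref{thm:H5} and \ref{thm:slit} is the following. Let $F=(\partial_1+i\partial_2)f$. Near a place where $F$ is almost extremal, no weighted average of $F$ is much longer than its mean. Take the weights $1+\re(e^{i\theta}\overline K)$, where $K$ is holomorphic. If $\int KF=0$, then these averages trace a complex circle about the mean, and complex convexity forces its radius, a multiple of $\|\int \overline KF\|$, to be small. In the plane, boundary terms prevent $\int KF$ from vanishing. On the two sides of a slit the boundary terms cancel. On the Heisenberg group they are absent, because there are rapidly decaying solutions of the tangential Cauchy--Riemann equation. We prove Theorem \ref{thm:slit} first, since it shows this mechanism most plainly.

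Several ingredients come from earlier work. The passage to an almost extremal location follows Burago--Kleiner \cite{BK}, Laakso \cite{La} and David--Eriksson-Bique \cite{DEB}. Telescoping a complex convexity inequality over scales is how martingale and Paley inequalities are proved for vector-valued analytic functions \cite{DGT,HP,BP}. The comparison of vertical and horizontal variation through Littlewood--Paley theory follows Lafforgue--Naor \cite{LaN}. The last step in the proof of Theorem \ref{thm:H3} is a version of the argument by which Franchi, Serapioni and Serra Cassano \cite{FSS} identify sets with constant normal.

We end the introduction with two remarks and two open problems.

\begin{remark}
The space $S_1$ has the Radon--Nikod\'ym property, so it was known not to contain the \textit{continuous} Heisenberg group. This gives no information about the discrete group, which, being locally finite, embeds in a reflexive space. To our knowledge, no unbounded lower bound was known for the distortion of $\Gamma^3_n$ or $\Gamma^5_n$ in $S_1$.
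\end{remark}

\begin{remark}
Theorem \ref{thm:H5} does not recover the sharp exponents where these are known. They are $1/2$ for $L^1$ \cite{NY18} and $1/q$ for the class of spaces that are uniformly convex of power type $q$ \cite{LaN}. For $S_1$, which contains Hilbert space, the distortion of $\Gamma^5_n$ now lies between constant multiples of $(\log n)^{1/6}$ and $(\log n)^{1/2}$.
\end{remark}

\begin{question}
Can the exponent $1/(3q)$ in Theorem \ref{thm:H5} be replaced by $1/q$? Does $\Gamma^3$ embed in some complex uniformly convex space?
\end{question}

\section{Notation and constructions}\label{sec:notation}

\subsection{Metric spaces and mappings}
A map $f$ into a Banach space has \textit{distortion} at most $D$ if some multiple of it satisfies
$$d(x,y)\le\|f(x)-f(y)\|\le D\,d(x,y)\quad\text{for all }x,y.$$
It is \textit{bi-Lipschitz} if its distortion is finite. A Lipschitz map is \textit{regular} if, for some $C$, the pre-image of each ball of radius $r$ is covered by $C$ balls of radius $Cr$. A space is \textit{Ahlfors $Q$-regular} if its balls of radius $r$, up to the diameter, have Hausdorff $Q$-measure comparable to $r^Q$. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$.

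\subsection{Complex convexity}
Let $\E$ denote the average over $\theta\in[0,2\pi]$. For a complex Banach space $B$, set
$$H(t)=\inf\{\E\|x+e^{i\theta}y\|-1:\ \|x\|=1,\ \|y\|=t\}.$$
We call $B$ \textit{complex uniformly convex} if $H(t)>0$ for all $t>0$. It has \textit{power type $q$} if $H(t)\ge ct^q$ on $[0,1]$ for some $c>0$. This is the uniform PL-convexity of \cite{DGT}. By \cite{Di}, it is equivalent to the original notion of Globevnik \cite{Gl}.

The examples mentioned above are as follows.
\begin{enumerate}
\item The dual of a $C^*$-algebra has power type $2$. This is due to Haagerup; see \cite{DGT,HP}. It covers complex $L^1$, $S_1$, and all preduals of von Neumann algebras.
\item The complexification of a Banach lattice of finite cotype has an equivalent norm of some power type \cite{DGT}.
\item A real uniformly convex space $B_0$ embeds in a uniformly convex complex space, namely $B_0+iB_0$ with the norm $(\E\|\re(e^{i\theta}z)\|^2)^{1/2}$.
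\end{enumerate}

We use complex convexity only in the following form.

\begin{lemma}\label{lem:modulus}
If $B$ is complex uniformly convex, there is a convex, strictly increasing function $h\colon[0,\infty)\to[0,\infty)$ with $h(0)=0$ such that
\begin{equation}\label{eq:modulus}
\E\|x+e^{i\theta}y\|\ge\|x\|+A\,h(\|y\|/A)\quad\text{whenever }A>0\text{ and }A\ge\|x\|.
\end{equation}
The same inequality holds in $L^1(\R^N;B)$. If $B$ has power type $q$, then $h(t)\ge c't^q$ on $[0,1]$ for some $c'>0$.
\end{lemma}

\begin{proof}
For unit vectors $x,y$, the function $t\mapsto\E\|x+te^{i\theta}y\|-1$ is convex and vanishes at $0$. So $H(t)/t$ is non-decreasing, and it is at most $1$. Let $h(t)=\int_0^tH(s)\,ds/s$. Then $h$ is convex and $h\le H$. If $x\neq0$, then
$$\E\|x+e^{i\theta}y\|-\|x\|\ge\|x\|H(\|y\|/\|x\|)\ge A\,H(\|y\|/A).$$
The case $x=0$ follows from $H(t)\le t$.

Now let $x,y\in L^1(\R^N;B)$ and $A>\|x\|_1$. Choose a positive function $A(p)\ge\|x(p)\|$ with integral $A$. Apply \eqref{eq:modulus} at each point $p$, integrate, and use Jensen's inequality for the probability measure $A(p)\,dp/A$. The case $A=\|x\|_1$ follows by continuity.
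\end{proof}

\subsection{Construction of the slit space}
Write points of $Q_0=[0,1]^3$ as $(x,z)$ with $x\in[0,1]^2$. Let $Q=S\times I$ be a dyadic subcube of side $s$, and let $z_0$ be the midpoint of $I$. The \textit{slit} of $Q$ is $\frac12S\times\{z_0\}$, where $\frac12S$ is the closed square concentric with $S$ of side $s/2$.

Let $d_n$ be the path metric on $Q_0$ with the slits of all cubes of side at least $2^{-n}$ removed. Let $J$ be the set of numbers in $(0,1)$ that are not dyadic rationals. The set $\Omega=[0,1]^2\times J$ meets no slit. On it the metrics $d_n$ increase to a metric $d$, which dominates the Euclidean metric and agrees with it on horizontal planes. We define $\M^3$ to be the completion of $(\Omega,d)$. The inclusion of $\Omega$ in $Q_0$ extends to a $1$-Lipschitz map $\pi\colon\M^3\to Q_0$.

\begin{lemma}\label{lem:slit}
Let $Q=S\times I$ be as above, let $x_0$ be the center of $S$, and let $z,z'\in I\cap J$.
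\begin{enumerate}
\item If $x\in\partial S$, then $d((x,z),(x,z'))=|z-z'|$.
\item We have $\diam(\Omega\cap Q)\le3s$.
\item If $z<z_0<z'$, then $d((x_0,z),(x_0,z'))\ge s/2$.
\end{enumerate}
Moreover, $\pi$ is regular and $\M^3$ is Ahlfors $3$-regular.
\end{lemma}

\begin{proof}
Slits of cubes larger than $Q$ lie at heights that are multiples of $s$. The other slits do not meet $\partial S\times[0,1]$. This gives (1). For (2), travel horizontally to $\partial S$, then vertically, then horizontally. For (3), note that a path between the two points must cross height $z_0$ outside the slit.

The closures $\widetilde Q$ of the sets $\Omega\cap Q$, for $Q$ of side $s$, cover $\M^3$ and satisfy $\pi(\widetilde Q)=Q$. The pre-image of a ball of radius $s$ meets boundedly many of them, so $\pi$ is regular by (2). Regular maps preserve Hausdorff measures up to constant factors \cite[Lemma 12.3]{DS}. A closed ball of radius $3s$ in $\M^3$ contains some $\widetilde Q$ and projects into a Euclidean ball of radius $3s$. Its measure is therefore comparable to $s^3$.
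\end{proof}

\subsection{Heisenberg groups}
For $m=1,2$, the group $\He^{2m+1}$ is $\C^m\times\R$ with the product
$$(w,t)(w',t')=\big(w+w',\,t+t'+\tfrac12\im(\bar w\cdot w')\big),\qquad \bar w\cdot w'=\textstyle\sum_j\bar w_jw_j'.$$
Lebesgue measure is invariant on both sides. With $w_j=x_j+iy_j$, the horizontal left-invariant vector fields are
$$X_j=\partial_{x_j}-\tfrac12y_j\partial_t,\qquad Y_j=\partial_{y_j}+\tfrac12x_j\partial_t.$$
Their commutator $[X_j,Y_j]=\partial_t=T$ is central. We drop the index when $m=1$.

We use the left-invariant Carnot--Carath\'eodory metric $d$, and write $|g|=d(0,g)$. The dilations $\delta_r(w,t)=(rw,r^2t)$ multiply distances by $r$ and volumes by $r^{2m+2}$. The discrete group $\Gamma^{2m+1}$ is generated by the $2m$ standard basis vectors of $\C^m=\R^{2m}$. It is a cocompact lattice, and we give it the metric $d$, which is comparable to the word metric.

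For a smooth function $f$ with values in $B$, put $\|\nabla f\|_1=\sum_j(\|X_jf\|_1+\|Y_jf\|_1)$. Integrating along a horizontal path gives
\begin{equation}\label{eq:translate}
\|f(\cdot\,g)-f\|_1\le|g|\,\|\nabla f\|_1.
\end{equation}

\section{Proof of Theorem \ref{thm:slit}}

We first show that, if the complex structure of the plane is allowed to vary, there are enough holomorphic polynomials to detect any function.

\begin{lemma}\label{lem:poly}
Every polynomial $P$ on $\R^2$ can be written as $P=\sum_{j=1}^mD_j\overline{K_j}$, where $D_j=\partial_1+\zeta_j\partial_2$ with $\im\zeta_j>0$, and $K_j$ is a polynomial with $D_jK_j=0$.
\end{lemma}

\begin{proof}
Let $D=\partial_1+\zeta\partial_2$ and $K=(x_2-\zeta x_1)^{k+1}$. Then $DK=0$ and
$$D\overline K=(k+1)(\zeta-\bar\zeta)(x_2-\bar\zeta x_1)^k.$$
For $k+1$ distinct non-real values of $\zeta$, these span the homogeneous polynomials of degree $k$, by the Vandermonde determinant.
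\end{proof}

A Lipschitz map $g$ from a square into $B$ need not be differentiable anywhere, but it has averaged derivatives. For a subsquare $S$, define $\int_S\partial_kg$ to be the boundary integral $\int_{\partial S}g\,n_k$, where $n$ is the outer normal. Its norm is at most $\operatorname{Lip}(g)|S|$. By linearity and density, this defines $\int W\partial_kg\in B$ for all scalar $W\in L^1$. Composing with a linear functional gives the usual integral, so integration by parts is valid.

\begin{proof}[Proof of Theorem \ref{thm:slit}]
Suppose that $f\colon\M^3\to B$ satisfies
$$b\,d(p,p')\le\|f(p)-f(p')\|\le d(p,p')$$
with $b>0$. Let $S_0=[-\frac12,\frac12]^2$. Choose a polynomial $P\ge0$ with $\int_{S_0}P=1$ and $\int_{S_0}|x|P\le b/8$, and decompose it as in Lemma \ref{lem:poly}. Set
$$C=\max_j\sup_{S_0}|K_j|,\qquad A=\max_j(1+|\zeta_j|),\qquad \eta=\frac A3\,h\Big(\frac b{16CmA}\Big)>0.$$

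For $z\in J$, the map $f_z=f(\cdot,z)$ is $1$-Lipschitz on $[0,1]^2$. Define
$$N(g,S)=\frac1{|S|}\sum_{k=1}^m\Big\|\int_SD_kg\Big\|,\qquad\Lambda=\sup N(f_z,S),$$
where the supremum is over $z\in J$ and dyadic squares $S$. It is finite. For fixed $S$, the quantity $N(g,S)$ is continuous under uniform convergence of $g$.

Choose $z$ and $S'$ with $N(f_z,S')>\Lambda-\eta$. Let $I$ be a dyadic interval of small length $s$ containing $z$, with midpoint $z_0$. By Lemma \ref{lem:slit}(2), the maps $f_{z'}$ converge uniformly as $z'\to z_0$ from above or from below. The two limits $f^+$ and $f^-$ are within $3s$ of $f_z$, and they satisfy $N(f^\pm,S)\le\Lambda$ for all dyadic $S$.

If $s$ is small enough, then $N(f^+,S')>\Lambda-2\eta$. By the triangle inequality, some dyadic square $S\subseteq S'$ of side $s$ has $N(f^+,S)>\Lambda-2\eta$. Let $x_0$ be its center, and define on $S_0$
$$g^\pm(x)=s^{-1}f^\pm(x_0+sx),\qquad u=g^+-g^-.$$
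By Lemma \ref{lem:slit}, the $2$-Lipschitz function $u$ vanishes on $\partial S_0$, and $\|u(0)\|\ge b/2$. All integrals below are over $S_0$. The vectors $a_k=\int D_kg^+=\int D_kg^-$ satisfy $\|a_k\|\le A$ and $\sum_k\|a_k\|>\Lambda-2\eta$. Approximating $W$ by dyadic step functions, we also have
\begin{equation}\label{eq:weights}
\sum_k\Big\|\int WD_kg^\pm\Big\|\le\Lambda\int W\quad\text{for all integrable }W\ge0.
\end{equation}

By the choice of $P$, we have $\|\int Pu\|\ge b/4$. We may integrate by parts without boundary terms, so there is an index $j$ for which
\begin{equation}\label{eq:moments}
\Big\|\int\overline{K_j}D_ju\Big\|\ge\frac b{4m},\qquad\int K_jD_ju=0.
\end{equation}
Consider the non-negative weights $W_\theta^\pm=1\pm C^{-1}\re(e^{i\theta}\overline{K_j})$ and the vectors
$$v_k(\theta)=\frac12\int W^+_\theta D_kg^++\frac12\int W_\theta^-D_kg^-=a_k+\frac1{2C}\int\re(e^{i\theta}\overline{K_j})D_ku.$$
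Since $W_\theta^++W_\theta^-=2$, \eqref{eq:weights} gives $\sum_k\|v_k(\theta)\|\le\Lambda$. For every $k$ we have $\E v_k=a_k$, so $\E\|v_k\|\ge\|a_k\|$. For $k=j$, \eqref{eq:moments} shows that $v_j(\theta)=a_j+e^{i\theta}y$ with $\|y\|\ge b/(16Cm)$. Therefore, by \eqref{eq:modulus},
$$\Lambda\ge\sum_k\E\|v_k\|\ge\sum_k\|a_k\|+3\eta>\Lambda+\eta,$$
which is impossible.
\end{proof}

\section{Proof of Theorem \ref{thm:H5}}

Throughout this section, $B$ is complex uniformly convex and $h$ is given by Lemma \ref{lem:modulus}. Theorem \ref{thm:H5} will follow from an inequality between vertical and horizontal variation.

\begin{theorem}\label{thm:vh}
There is an absolute constant $c>0$ such that every non-zero, smooth, compactly supported $f\colon\He^5\to B$ satisfies
$$\sum_{j\in\Z}h(c\beta_j^3)\le1,\qquad\text{where}\quad\beta_j=\frac{\|f(\cdot\,(0,4^j))-f\|_1}{2^j\|\nabla f\|_1}.$$
\end{theorem}

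We need some notation for convolutions. For a finite complex measure $k$ on a Heisenberg group, let
$$R_kf(p)=\int f(pg)\,dk(g).$$
Then $\|R_kf\|_1\le\|k\|\,\|f\|_1$ and $R_kR_{k'}=R_{k*k'}$. If $V$ is a left-invariant field and $V^r$ is the corresponding right-invariant field, then $R_kV=-R_{Vk}$ and $VR_k=-R_{V^rk}$.

The \textit{transform} of $k$ is the family $k_\lambda(w)=\int e^{i\lambda t}k(w,t)\,dt$, for $\lambda\in\R$. It determines $k$. The transform of $k*k'$ is the twisted convolution
$$(k_\lambda\times k'_\lambda)(w)=\int k_\lambda(u)k'_\lambda(w-u)e^{\frac{i\lambda}2\im(\bar u\cdot w)}\,du.$$
Let $L=-\sum_j(X_j^2+Y_j^2)$. On kernels that are radial in $w$, both $L$ and its right-invariant counterpart act on the transform as
$$L_\lambda=-\Delta+\lambda^2|w|^2/4.$$
On $\He^3$, the fields $Z=X+iY$ and $\overline Z=X-iY$ act on the transform as $2\partial_{\bar w}+\lambda w/2$ and $2\partial_w-\lambda\bar w/2$. Hence, for $\lambda>0$, they send the Gaussian
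$$g_\lambda(w)=e^{-\lambda|w|^2/4}$$
to $0$ and $-\lambda\bar wg_\lambda$, respectively.

Fix $\chi\in C_c^\infty(0,\infty)$ with $\sum_{k\in\Z}\chi(4^k\lambda)=1$ for all $\lambda>0$. Fix also $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on the support of $\chi$. Let $K$ be the Schwartz function on $\He^3$ with transform $\chi(\lambda)g_\lambda$. Then $ZK=0$ and $\int K=0$. Let $K^k=2^{-4k}K\circ\delta_{2^{-k}}$.

Each unit vector $\omega\in\C^2$ gives a copy $\{(s\omega,t):s\in\C,\ t\in\R\}$ of $\He^3$ in $\He^5$. Through this copy, a kernel $k$ on $\He^3$ acts on functions on $\He^5$ by an operator $R^\omega_k$. The field $\overline Z$ becomes $\overline Z_\omega=\sum_j\omega_j(X_j-iY_j)$.

The first lemma is the only place in this section where the geometry of $B$ enters.

\begin{lemma}\label{lem:paley}
There is an absolute constant $c_0>0$ such that, if $f\colon\He^5\to B$ is smooth and compactly supported, $|\omega|=1$, $A>0$ and $A\ge\|\nabla f\|_1$, then
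$$\sum_{k\in\Z}h\big(c_0\|R^\omega_{K^k}\overline Z_\omega f\|_1/A\big)\le1.$$
\end{lemma}

\begin{proof}
Let $q_s$ be the heat kernel of $L$ on $\He^3$. These kernels are continuous probability densities that form a convolution semigroup, with $q_s=s^{-2}q_1\circ\delta_{1/\sqrt s}$ and $q_1(0)>0$; see \cite{Fo75}. The Poisson kernels
$$P_r=\frac r{2\sqrt\pi}\int_0^\infty s^{-3/2}e^{-r^2/4s}q_s\,ds$$
are probability densities and dilates of one another. They satisfy $P_r*P_{r'}=P_{r+r'}$ and $k*P_r=e^{-r\sqrt L}k$. Integrating only over $s\ge C(1+|g|)^2$ gives $P_1(g)\gtrsim(1+|g|)^{-5}$.

Let $K^\flat$ be the Schwartz function with transform $e^{\sqrt\lambda}\chi(\lambda)g_\lambda$. Since $L_\lambda g_\lambda=\lambda g_\lambda$ on $\C$, we have $K^\flat*P_1=K$. Choose $c_0>0$ with $2c_0|K^\flat|\le P_1$. Then
$$W_\theta=P_1+2c_0\re(e^{i\theta}K^\flat)$$
is a probability density for every $\theta$.

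Put $F=\overline Z_\omega f$, so that $\|F\|_1\le A$. Since $\overline Z\,\overline K=0$, integration by parts gives $R^\omega_{\overline K}F=0$. Thus
$$R^\omega_{W_\theta}R^\omega_{P_1}F=R^\omega_{P_2}F+c_0e^{i\theta}R^\omega_KF.$$
The left side has norm at most $\|R^\omega_{P_1}F\|_1$. We average over $\theta$ and apply Lemma \ref{lem:modulus}. Doing the same with all kernels dilated by $2^k$, we obtain
$$A\,h\big(c_0\|R^\omega_{K^k}F\|_1/A\big)\le\|R^\omega_{P_{2^k}}F\|_1-\|R^\omega_{P_{2^{k+1}}}F\|_1.$$
The sum of the right sides over $k$ telescopes to at most $A$.
\end{proof}

Next we show that the operators in Lemma \ref{lem:paley}, taken together, detect all vertical oscillation. This is where the second complex dimension is needed. We use three identities, of which the second is the one in von Neumann's proof of the Stone--von Neumann theorem; see \cite{Fo89}.

\begin{lemma}\label{lem:gauss}
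Let $\lambda>0$, let $e_\lambda(w)=(1-\lambda|w|^2/2)g_\lambda(w)$, and let $p_\lambda=(\lambda/2\pi)^2g_\lambda$. Write $\varepsilon_a$ for the unit mass at $a$.
\begin{enumerate}
\item On $\C$, we have $(wg_\lambda)\times(\bar wg_\lambda)=-4\pi\lambda^{-2}e_\lambda$.
\item On $\C^2$, we have $p_\lambda\times k\times p_\lambda=(\int kg_\lambda)\,p_\lambda$ for all $k\in L^1$.
\item On $\C^2$, we have $L_\lambda\big(e_\lambda/(\pi|w|^2)\big)=4\pi(\varepsilon_0-p_\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, we may take $\lambda=2$ in (1) and (2). Write $g=g_2$. Completing the square gives
$$\big((\varphi g)\times(\psi g)\big)(w)=g(w)\int_{\C^m}\varphi(u)\psi(w-u)e^{-|u|^2+\bar u\cdot w}\,du.$$
For entire $\varphi$ of exponential type, $\int\varphi(u)e^{-|u|^2+\bar u\cdot w}\,du=\pi^m\varphi(w)$. Take $m=1$ and $\varphi(u)=u$, and differentiate in $w$ to get $\int|u|^2e^{-|u|^2+\bar uw}\,du=\pi$. Hence $(wg)\times(\bar wg)=\pi(|w|^2-1)g$, which is (1).

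For (2), we have $\varepsilon_a\times g=g(a)e^{\bar a\cdot w}g$, and therefore $g\times\varepsilon_a\times g=\pi^2g(a)g$. Now integrate against $k(a)\,da$.

For (3), put $r=|w|$. On $\R^4\setminus\{0\}$, a radial function $\varphi$ satisfies $\Delta(\varphi/r^2)=(\varphi''-\varphi'/r)/r^2$. Also $-\Delta r^{-2}=4\pi^2\varepsilon_0$. It follows that $L_\lambda(g_\lambda/r^2)=4\pi^2\varepsilon_0$. Finally, $L_\lambda g_\lambda=2\lambda g_\lambda$ on $\C^2$, and $e_\lambda/r^2=g_\lambda/r^2-\lambda g_\lambda/2$.
\end{proof}

Let $S_k$ be convolution in the variable $t$ given by $R_{\sigma}$, where $\sigma$ has transform $\chi(4^k\lambda)\varepsilon_0$. With $d\omega$ the uniform probability measure on the unit sphere of $\C^2$, set
$$\gamma_k(f)=\int\|R^\omega_{K^k}\overline Z_\omega f\|_1\,d\omega.$$
We also use the automorphisms
$$\alpha(x_1,y_1,x_2,y_2,t)=(2x_1,y_1/2,x_2,y_2,t),\qquad\iota(w,t)=(\bar w,-t).$$
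They preserve volume, commute with dilations, and increase $\|\nabla f\|_1$ by a factor of at most $2$.

\begin{lemma}\label{lem:detect}
For smooth, compactly supported $f\colon\He^5\to B$ and $k\in\Z$,
$$2^{-k}\|S_kf\|_1\lesssim\|\nabla f\|_1^{2/3}\big(\gamma_k(f)+\gamma_k(f\circ\alpha)\big)^{1/3}.$$
\end{lemma}

\begin{proof}
Replacing $f$ by $f\circ\delta_{2^k}$, we may assume that $k=0$.

Let $E'$ and $K'$ be the Schwartz functions on $\He^3$ with transforms $\chi e_\lambda$ and $-(\lambda/4\pi)\tilde\chi\,wg_\lambda$. The transform of $-\overline ZK$ is $\lambda\chi\,\bar wg_\lambda$. So $E'=K'*(-\overline ZK)$ by Lemma \ref{lem:gauss}(1), and hence $R^\omega_{E'}=R^\omega_{K'}R^\omega_K\overline Z_\omega$.

The average of $R^\omega_{E'}$ over $\omega$ is $R_E$, for a kernel $E$ on $\He^5$ that is radial in $w$. By polar coordinates, $E$ has transform $\chi e_\lambda/(\pi|w|^2)$. We thus have
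$$\|R_Ef\|_1\lesssim\gamma_0(f).$$
Let $\Pi$ be the Schwartz function on $\He^5$ with transform $\chi p_\lambda$. By Lemma \ref{lem:gauss}(3),
$$G:=S_0f-R_\Pi f=\frac1{4\pi}LR_Ef.$$

We claim that $\|\nabla G\|_1\lesssim\|\nabla f\|_1$. Indeed, $S_0$ commutes with the horizontal fields. For such a field $V$, we have $VR_\Pi f=-R_{V^r\Pi}f$, and $V^r\Pi$ is a Schwartz function with integral zero, so \eqref{eq:translate} applies.

Let $\varphi_r$ be the dilate to scale $r$, normalized in $L^1$, of a fixed smooth, compactly supported probability density. By \eqref{eq:translate} and the identity $R_{\varphi_r}L=R_{L\varphi_r}$,
$$\|G\|_1\le\|G-R_{\varphi_r}G\|_1+\|R_{\varphi_r}G\|_1\lesssim r\|\nabla f\|_1+r^{-2}\gamma_0(f).$$
Optimizing in $r>0$ gives
\begin{equation}\label{eq:first}
\|S_0f-R_\Pi f\|_1\lesssim\|\nabla f\|_1^{2/3}\gamma_0(f)^{1/3}.
\end{equation}
Apply this to $f\circ\alpha$ and change variables. With $\Pi'=\Pi\circ\alpha^{-1}$, we get
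\begin{equation}\label{eq:second}
\|S_0f-R_{\Pi'}f\|_1\lesssim\|\nabla f\|_1^{2/3}\gamma_0(f\circ\alpha)^{1/3}.
\end{equation}

The transform of $\Pi'$ is $\chi p'_\lambda$, where $p'_\lambda=p_\lambda\circ\alpha^{-1}$. A Gaussian integral gives $\int p'_\lambda g_\lambda=4/5$. So $p_\lambda\times p'_\lambda\times p_\lambda=\frac45p_\lambda$ by Lemma \ref{lem:gauss}(2), and therefore
$$\varepsilon_0=(\varepsilon_0-p_\lambda)+5\,p_\lambda\times p'_\lambda\times(\varepsilon_0-p_\lambda)+5\,p_\lambda\times(\varepsilon_0-p'_\lambda).$$
Multiply this by $\chi=\tilde\chi\chi$. Since $\tilde\chi\,p_\lambda\times p_\lambda'$ and $\tilde\chi p_\lambda$ are transforms of Schwartz functions, we obtain
$$\|S_0f\|_1\lesssim\|S_0f-R_\Pi f\|_1+\|S_0f-R_{\Pi'}f\|_1.$$
The lemma now follows from \eqref{eq:first} and \eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vh}]
Normalize so that $\|\nabla f\|_1=1$. Let $\gamma_k$ be the average of $\gamma_k(f')$ over the four functions $f'=f$, $f\circ\alpha$, $f\circ\iota$ and $f\circ\iota\circ\alpha$. Lemma \ref{lem:paley} with $A=2$, together with the convexity of $h$, gives
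\begin{equation}\label{eq:gamma}
\sum_kh(c_0\gamma_k/2)\le1.
\end{equation}

Let $U_k$ be defined like $S_k$, with $\chi(4^k|\lambda|)$ in place of $\chi(4^k\lambda)$. The map $\iota$ reverses the sign of $\lambda$. So Lemma \ref{lem:detect}, applied to $f$ and $f\circ\iota$, gives $\|U_kf\|_1\lesssim2^k\gamma_k^{1/3}$.

Write $\Delta_jf=f(\cdot\,(0,4^j))-f$. The operator $U_k$ is unchanged by composition with the multiplier $\tilde\chi(4^k|\lambda|)$, which is convolution in $t$ with a Schwartz function at scale $4^k$. Hence
$$\|\Delta_jU_kf\|_1\lesssim\min\{1,4^{j-k}\}\|U_kf\|_1.$$
Moreover, $\sum_k\Delta_jU_kf=\Delta_jf$ in $L^1$. Indeed, $\sum_{|k|\le N}U_k$ is the difference of an approximate identity in $t$ and a smoothing at scale $4^N$, and the latter sends $\Delta_jf$ to a function of norm $O(4^{j-N}\|f\|_1)$.

We conclude that $\beta_j\lesssim\sum_k2^{-|j-k|}\gamma_k^{1/3}$. The weights $\frac132^{-|j-k|}$ sum to $1$ in each index. By Jensen's inequality for $t^3$ and then for $h$, there is an absolute $c>0$ with
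$$h(c\beta_j^3)\le\sum_k\tfrac132^{-|j-k|}\,h(c_0\gamma_k/2).$$
Sum over $j$ and use \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H5}]
Let $n$ be large, and suppose that $g\colon\Gamma^5_n\to B$ satisfies $g(0)=0$ and
$$d(a,a')\le\|g(a)-g(a')\|\le D\,d(a,a').$$
Fix a smooth, compactly supported $\psi\ge0$ with $\sum_{a\in\Gamma^5}\psi(a^{-1}p)=1$ for all $p$. Fix a smooth $\eta$ that equals $1$ on $\{|p|\le\frac14\}$ and is supported in $\{|p|\le\frac12\}$. Define
$$f(p)=\eta(\delta_{1/n}p)\sum_{a\in\Gamma^5_n}\psi(a^{-1}p)g(a).$$
The horizontal derivatives of $f$ are $O(D)$ pointwise, so $\|\nabla f\|_1\lesssim Dn^6$. If $|p|\le n/4$, then $f(p)$ is within $O(D)$ of $g(a)$, where $a$ is a nearest lattice point to $p$.

Consequently, for a suitable absolute constant $C$, we have $\|f(p(0,4^j))-f(p)\|\gtrsim2^j$ whenever $|p|\le n/8$ and $CD\le2^j\le n/C$. For these $j$ we get $\beta_j\gtrsim1/D$. Theorem \ref{thm:vh} now gives
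$$\big(\log_2(n/D)-C'\big)\,h(c'D^{-3})\le1$$
with absolute constants $c',C'>0$. Thus $D$ cannot stay bounded as $n\to\infty$. If $B$ has power type $q$, then either $D\ge\sqrt n$, or $D^{3q}$ is at least a multiple of $\log n$ that depends only on $B$.
\end{proof}

\section{Proof of Theorem \ref{thm:H3}}

Let $\cA$ be a unital $C^*$-algebra. For a map $f\colon\He^3\to\cA^*$ and $a\in\cA$, write $f_a(p)=f(p)(a)$. We call $f$ \textit{hermitian} if $f_{a^*}=\overline{f_a}$ for all $a$. For a pair $a,b\in\cA$, viewed as a column, set
$$\|(a,b)\|=\|a^*a+b^*b\|^{1/2}.$$
We call a hermitian Lipschitz map $f$ \textit{extremal} if there are $\Lambda>0$ and $u,v\in\cA$ with $\|(u,v)\|\le1$ such that
\begin{equation}\label{eq:extremal}
\|Xf_a+Yf_b\|_\infty\le\Lambda\|(a,b)\|\ \text{ for all }a,b\in\cA,\qquad Xf_u+Yf_v=\Lambda\ \text{ a.e.}
\end{equation}
We will show that an embedding has an extremal blow-up, and that extremal maps collapse the center.

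\begin{lemma}\label{lem:blowup}
If the balls $\Gamma^3_n$ embed with uniformly bounded distortion in duals of $C^*$-algebras, then there is an extremal bi-Lipschitz map from $\He^3$ into the dual of a unital $C^*$-algebra.
\end{lemma}

\begin{proof}
Fix a non-principal ultrafilter on $\mathbb N$. A bounded sequence $\varphi_n\in\cA_n^*$ defines a functional $(a_n)\mapsto\lim\varphi_n(a_n)$ on the $\ell^\infty$-sum of the algebras $\cA_n$. Its norm is $\lim\|\varphi_n\|$.

Let $g_n\colon\Gamma^3_n\to\cA_n^*$ be the embeddings, normalized to be uniformly bi-Lipschitz with $g_n(0)=0$. We may assume that $\cA_n$ is unital, by passing to its bidual. For $p\in\He^3$, evaluate $n^{-1/2}g_n$ at a point of $\Gamma_n^3$ nearest to $\delta_{\sqrt n}p$, and take the limit. This gives a bi-Lipschitz map $f\colon\He^3\to\cA^*$ with $\cA$ unital. Replacing $f$ by the pair of its real and imaginary parts, in $(\cA\oplus\cA)^*$, we may assume that it is hermitian.

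Let $\Lambda\in(0,\infty)$ be the best constant in the inequality in \eqref{eq:extremal}. For each $n$, choose $u_n,v_n$ with $\|(u_n,v_n)\|\le1$ and a Lebesgue point $p_n$ of $Xf_{u_n}+Yf_{v_n}$ at which this function is real and at least $\Lambda-n^{-5}$. Choose $r_n>0$ so small that the average of $|Xf_{u_n}+Yf_{v_n}-\Lambda|$ over the ball of radius $nr_n$ about $p_n$ is at most $2n^{-5}$. Define
$$f^n(p)=r_n^{-1}\big(f(p_n\delta_{r_n}p)-f(p_n)\big).$$
The ball of radius $n$ has volume $O(n^4)$, so $Xf^n_{u_n}+Yf^n_{v_n}\to\Lambda$ in $L^1_{\rm loc}$.

Let $F\colon\He^3\to\ell^\infty(\cA)^*$ be the limit of the maps $f^n$. It is hermitian and bi-Lipschitz. For $a=(a_n)$, the scalar functions $f^n_{a_n}$ are uniformly Lipschitz, so they converge to $F_a$ locally uniformly along the ultrafilter. Their horizontal derivatives then converge as distributions. Hence $F$ satisfies \eqref{eq:extremal} with $u=(u_n)$ and $v=(v_n)$.
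\end{proof}

If $F$ is extremal and $W$ is a smooth, compactly supported probability density, then so is the map
$$f(p)=\int W(g)F(gp)\,dg,$$
in the sense that it satisfies \eqref{eq:extremal} with the same $\Lambda$, $u$ and $v$. Here the integral is taken in the weak-$*$ sense. All the functions $f_a$ are smooth, so \eqref{eq:extremal} holds at every point. We call such a map $f$ a \textit{smooth extremal map}. The next lemma is a polar decomposition of its derivative.

\begin{lemma}\label{lem:polar}
Let $f$ be a smooth extremal map, and define $\rho_p(a)=Xf_{ua}(p)+Yf_{va}(p)$. Then $\rho_p$ is a positive functional of norm $\Lambda$, and for all $a\in\cA$,
\begin{equation}\label{eq:polar}
Xf_a(p)=\rho_p(u^*a)=\rho_p(au),\qquad Yf_a(p)=\rho_p(v^*a)=\rho_p(av).
\end{equation}
Moreover, $\rho_p(a(uv-vu))$ does not depend on $p$.
\end{lemma}

\begin{proof}
By \eqref{eq:extremal}, $\|\rho_p\|\le\Lambda=\rho_p(1)$, so $\rho_p$ is positive.

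For a column $e=(a,b)$, let $\psi(e)=Xf_a(p)+Yf_b(p)$. Let $c$ be the column $(u,v)$, and put $q=1-c^*c$, so that $0\le q\le1$. For $\tau\in\C$, consider the column $y=c+\tau(e-cc^*e)$. With $x=\tau c^*e$, we have
$$y^*y=1-q+qx+x^*q+O(|\tau|^2).$$
Since $-q\le-q^2$ and $-q^2+qx+x^*q\le x^*x$, it follows that $\|y\|\le1+O(|\tau|^2)$. Thus
$$|\Lambda+\tau\psi(e-cc^*e)|\le\Lambda+O(|\tau|^2).$$
This forces $\psi(e)=\psi(cc^*e)=\rho_p(u^*a+v^*b)$, which gives the first equality in each half of \eqref{eq:polar}. The second follows by replacing $a$ with $a^*$ and conjugating, since $f$ and $\rho_p$ are hermitian.

Now let $g=f_{u^*a-au}$. By \eqref{eq:polar},
\begin{align*}
Xg&=\rho(u^*au)-\rho(u^*au)=0,\\
Yg&=\rho(u^*av)-\rho(auv)=\rho(a(vu-uv)).
\end{align*}
Hence $XYg=Tg$ and $X^2Yg=TXg=0$. So the bounded function $Yg$ is affine along each integral line of $X$, and must be constant along it. Exchanging the roles of $(X,u)$ and $(Y,v)$ shows that $\rho(a(uv-vu))$ is also constant along the integral lines of $Y$. It is therefore constant.
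\end{proof}

Lemma \ref{lem:polar} says that $u$ and $v$ behave like commuting self-adjoint operators on the part of $\rho_p$ that varies with $p$. This lets us recover a family of ordinary directions in the plane.

\begin{lemma}\label{lem:collapse}
If $f$ is a smooth extremal map, then $Tf_a=0$ for all $a\in\cA$.
\end{lemma}

\begin{proof}
We may assume that $a\ge0$. Consider the algebra of polynomials in two non-commuting variables $U,V$, with the involution $P\mapsto P^\sharp$ for which $U$ and $V$ are self-adjoint. Define
$$\omega_p(P)=\rho_p(aP(u,v)).$$
By \eqref{eq:polar}, $\rho_p(xu)=\rho_p(u^*x)$ and $\rho_p(xv)=\rho_p(v^*x)$. Applying these repeatedly gives
\begin{equation}\label{eq:move}
\rho_p(xP^\sharp(u,v))=\rho_p(P(u,v)^*x)\quad\text{for all }x\in\cA.
\end{equation}
Hence $\omega_p(PP^\sharp)=\rho_p(P(u,v)^*aP(u,v))\ge0$, so $\omega_p$ is positive.

Since $\|u\|\le1$, the numbers $\omega_p(PU^nP^\sharp)$ are bounded in $n$ for each $P$. Repeated use of the Cauchy--Schwarz inequality gives
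$$\omega_p(PU^2P^\sharp)\le\omega_p(PP^\sharp)^{1-2^{-k}}\,\omega_p(PU^{2^{k+1}}P^\sharp)^{2^{-k}}.$$
Letting $k\to\infty$, we find that $\omega_p(PU^2P^\sharp)\le\omega_p(PP^\sharp)$. The same holds for $V$. Thus $U$ and $V$ act as self-adjoint contractions in the GNS representation of $\omega_p$. So $\omega_p$ extends to a positive functional on the universal unital $C^*$-algebra $\cB$ generated by two self-adjoint contractions.

Let $\mathcal I$ be the closed ideal of $\cB$ generated by $UV-VU$. Then $\cB/\mathcal I=C([-1,1]^2)$, where $U$ and $V$ become the coordinates $\sigma$ and $\tau$. By \eqref{eq:move} and the last assertion of Lemma \ref{lem:polar}, the restriction of $\omega_p$ to $\mathcal I$ does not depend on $p$. Let $(e_i)$ be an approximate unit of $\mathcal I$. It converges weak-$*$ to a central projection $z\in\cB^{**}$. The functional
$$\omega^0(x)=\omega_p(xz)=\lim_i\omega_p(xe_i)$$
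does not depend on $p$. The difference $\mu_p=\omega_p-\omega^0$ is positive and vanishes on $\mathcal I$, so it is a positive measure on $[-1,1]^2$. Its mass is at most $\Lambda\|a\|$.

For an ordinary polynomial $P(\sigma,\tau)$, let $m[P](p)=\int P\,d\mu_p$. This is a smooth function of $p$. Let $f[P]=f_{aP(u,v)}$, where we write the powers of $u$ first in each monomial. By \eqref{eq:polar},
$$Xf[P]=m[\sigma P]+\text{const},\qquad Yf[P]=m[\tau P]+\text{const}.$$
Therefore
\begin{equation}\label{eq:T}
Tf[P]=Xm[\tau P]-Ym[\sigma P],
\end{equation}
and $Xf[\tau P]-Yf[\sigma P]$ is constant. Apply $T$ to the latter function and use \eqref{eq:T}. The result is
$$X^2m[\tau^2P]-(XY+YX)m[\sigma\tau P]+Y^2m[\sigma^2P]=0.$$
In terms of the field $W=\tau X-\sigma Y$, this says that
\begin{equation}\label{eq:W}
\iint W^2\varphi\,d\mu_p\,dp=0
\end{equation}
whenever $\varphi(p,\sigma,\tau)$ is a test function in $p$ times a polynomial in $(\sigma,\tau)$. Approximating in $(\sigma,\tau)$ by Bernstein polynomials, we obtain \eqref{eq:W} for all smooth, compactly supported $\varphi$ on $\He^3\times[-1,1]^2$.

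Now let $\varphi\ge0$ be a test function on $\He^3$, and set
$$\Phi(r)=\iint\varphi\big(p\exp(r(\tau X-\sigma Y))\big)\,d\mu_p(\sigma,\tau)\,dp.$$
By \eqref{eq:W}, $\Phi''=0$. Since $\Phi\ge0$ on all of $\R$, it is constant. Using \eqref{eq:T} with $P=1$, we get
$$0=\Phi'(0)=\int\big(m[\tau]X\varphi-m[\sigma]Y\varphi\big)\,dp=-\int\varphi\,Tf_a\,dp.$$
As $\varphi\ge0$ was arbitrary, $Tf_a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H3}]
Suppose that the balls $\Gamma^3_n$ embed with uniformly bounded distortion, and let $F$ be the extremal bi-Lipschitz map given by Lemma \ref{lem:blowup}. By Lemma \ref{lem:collapse}, each smoothing $p\mapsto\int W(g)F(gp)\,dg$ is constant on the center of $\He^3$. Letting $W$ concentrate at the identity, we see that $F$ is constant on the center, so it is not injective. This contradiction proves the first assertion. The second follows because the predual of a von Neumann algebra embeds isometrically in its dual.
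\end{proof}

\end{document}
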